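\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{A dimension-free $A_p$ theorem for the Riesz vector}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Riesz vector on $\R^n$ has norm at most $C_pQ_p(w)^{\max\{1,1/(p-1)\}}$ on $L^p_w$, where $1<p<\infty$, $Q_p(w)$ is the classical $A_p$ characteristic over Euclidean balls, and $C_p$ depends only on $p$. A matching lower bound holds uniformly in $n$. Earlier dimension-free estimates of this kind used the Poisson characteristic, which can be infinite for $A_p$ weights. We also prove the estimate for the heat characteristic and for a truncated Poisson characteristic. The last version contains the theorem of Domelevo, Petermichl and Wittwer.
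\end{abstract}

\section{Introduction}

Let $w$ be a weight on $\R^n$, let $1<p<\infty$, and put $\sigma=w^{-1/(p-1)}$. The class $A_p$ is defined by the finiteness of
\[
Q_p(w)=\sup_B\av{w}_B\av{\sigma}_B^{p-1},
\]
where $B$ ranges over Euclidean balls. The Riesz vector $\vec R$ is bounded on $L^p_w$ for all such weights \cite{CF}. Petermichl \cite{P} found the optimal dependence on the weight,
\begin{equation}\label{classical}
\|\vec R\|_{L^p_w\to L^p_w}\le C_{n,p}\,Q_p(w)^{r_p},\qquad r_p=\max\{1,1/(p-1)\},
\end{equation}
and Hyt\"onen \cite{Hy} extended this to all Calder\'on--Zygmund operators. Without a weight the constant need not depend on $n$, by a theorem of Stein \cite{St}. Ouyang, Spector and Stockdale \cite{OSS} recently proved the same for the weak type $(1,1)$ constant.

Domelevo, Petermichl and Wittwer \cite{DPW} removed the dimension from \eqref{classical} by replacing $Q_p$ with the Poisson characteristic $\tilde Q_p$. Their result was extended to manifolds by Dahmani \cite{Da} for $p=2$, and by Domelevo, Petermichl and \v Skreb \cite{DPS} for all $p$. The replacement has a price: as shown in \cite{DPW}, for $n\ge2$ there are $A_2$ weights with $\tilde Q_2(w)=\infty$. For related questions on radial weights see Criado and Soria \cite{CS}. Slavin and Zatitskii \cite{SZ} pass from balls to the heat kernel in BMO, with a loss of $\sqrt n$. We know of no earlier dimension-free bound for $\vec R$ by any function of $Q_p(w)$.

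Here we show that \eqref{classical} holds as it stands with a constant independent of $n$. As in Gundy and Varopoulos \cite{GV} and in \cite{DPS}, we estimate $\vec R$ through martingales. Ours come from a random walk whose steps shrink geometrically. Each step is a uniform point of a ball, preceded by a much smaller Gaussian on which we put all derivatives. We do not bound the martingale characteristic of $w$ by a multiple of $Q_p(w)$. We show instead that wherever it exceeds $Q_p(w)$, both $w$ and $\sigma$ are correspondingly less concentrated than the $A_p$ condition would allow. The gain compensates for the loss in a mixed estimate of $A_p$--$A_\infty$ type.

\section{Notation}

The operator $\vec R=(R_1,\dots,R_n)$ has Fourier multiplier $i\zeta/|\zeta|$. Vectors carry the Euclidean norm and matrices the Hilbert--Schmidt norm. We write $w(D)=\int_Dw$, $\av w_D=w(D)/|D|$ and $p'=p/(p-1)$. No constant depends on $n$ or $w$ unless this is indicated.

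Let $P_t=e^{-t\sqrt{-\Delta}}$ and $H_t=e^{t\Delta/2}$, and put
\[
S_t=\frac1t\int_t^{2t}H_s\,ds .
\]
The heat characteristic is
\[
Q_p^H(w)=\sup_{x,t}H_tw(x)\,(H_t\sigma(x))^{p-1}.
\]
Using $P_t$ or $S_t$ in place of $H_t$ defines $\tilde Q_p(w)$ and $Q^S_p(w)$. The kernel of $S_t$ is comparable to one dyadic piece of the subordination formula for $P_{\sqrt t}$, so we call $Q_p^S$ the truncated Poisson characteristic. Each of the four characteristics is at least $1$ and satisfies
\begin{equation}\label{dual}
Q_{p'}(\sigma)=Q_p(w)^{1/(p-1)}.
\end{equation}

\section{Main results}

\begin{theorem}\label{main}
For every $1<p<\infty$ there is a constant $C_p$ such that, for all $n\ge1$ and all $w\in A_p(\R^n)$,
\[
\|\vec R\|_{L^p_w\to L^p_w}\le C_p\,Q_p(w)^{r_p}.
\]
In particular $\|\vec R\|_{L^2_w\to L^2_w}\le C\,Q_2(w)$ with an absolute constant.
\end{theorem}

The comparison $Q_2\lesssim\tilde Q_2$ in \cite{DPW} has a dimensional constant. We therefore add a version that formally contains the estimate of \cite{DPW}.

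\begin{theorem}\label{flows}
Theorem \ref{main} also holds with $Q_p^H(w)$ or $Q_p^S(w)$ in place of $Q_p(w)$. Both are finite for every $w\in A_p$, and $Q_p^S(w)\le10^p\tilde Q_p(w)$.
\end{theorem}

Theorem \ref{main} is optimal in every dimension, up to a factor depending only on $p$.

\begin{theorem}\label{sharp}
There is $c_p>0$ such that, for all $n\ge1$ and $A\ge1$,
\[
c_pA^{r_p}\le\sup_{Q_p(w)\le A}\|\vec R\|_{L^p_w\to L^p_w}\le C_pA^{r_p}.
\]
\end{theorem}

We have not optimized $C_p$. The proof uses the geometry of balls, and we make no claim about the characteristic defined by cubes.

\section{The dimension-free estimate}\label{proofsec}

Write $Q=Q_p(w)$. By duality and density it suffices to prove
\begin{equation}\label{bilinear}
|(\vec Rf,\vec g)|\le C_pQ^{r_p}\|f\|_{L^p_w}\|\vec g\|_{L^{p'}_\sigma}
\end{equation}
for nonzero real $f,\vec g\in C_c^\infty$. Put $U=|f|$ and $V=|\vec g|$.

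Let $0<\e\le1/4$; it will be chosen depending only on $p$. Take independent random vectors $\gamma_k,\xi_k$, $k\ge0$, where $\gamma_k$ is a standard Gaussian and $\xi_k$ is uniform in $B(0,\sqrt n)$. Set
\[
W=\sum_{k\ge0}\e^k(\e\gamma_k+\xi_k),\qquad N_t\varphi(x)=\E\varphi(x+tW).
\]
The law of $W$ is radial and each coordinate has variance at most $2$. For fixed $x\in\R^n$ and $t>0$ put
\[
t_k=\e^kt,\qquad X=x+tW,\qquad X_k=x+\sum_{j<k}t_j(\e\gamma_j+\xi_j).
\]
Let $\F_k$ be generated by $\gamma_j,\xi_j$ for $j<k$, and let $\F_k^+$ be generated by $\F_k$ and $\gamma_k$. Write $\E_k=\E[\,\cdot\,|\F_k]$. Inside expectations, a function $\varphi$ on $\R^n$ stands for $\varphi(X)$, and
\[
\varphi_k=\E_k\varphi=N_{t_k}\varphi(X_k),\qquad \varphi_k^+=\E[\varphi\,|\,\F_k^+].
\]
The variables $U_k,V_k,U_k^+,V_k^+$ are strictly positive, since Gaussian steps remain to be taken. Ball averages of $w$ and $\sigma$ grow at most polynomially in the centre, so $w(X)$ and $\sigma(X)$ are integrable. We also need
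\[
\overline w_k=\big(\E_k(w_k^+)^2\big)^{1/2},\qquad \underline w_k=\big(\E_kw^{1/2}\big)^2,
\]
and the analogous $\overline\sigma_k,\underline\sigma_k$. Thus $\underline w_k\le w_k\le\overline w_k$.

\subsection{Five lemmata}

The first lemma involves no weight. It plays the role of a sparse domination; for the link between sparse forms and bisublinear maximal functions see \cite{CDO}.

\begin{lemma}\label{domination}
Let $\ell>1$, and put $\overline U_k=(\E_k(U_k^+)^\ell)^{1/\ell}$ and $\overline V_k=(\E_k(V_k^+)^\ell)^{1/\ell}$. Then
\[
|(\vec Rf,\vec g)|\le C_{\e,\ell}\sup_{t>0}\int_{\R^n}\E\sup_k\overline U_k\overline V_k\,dx .
\]
\end{lemma}

\begin{proof}
Write $\E e^{i\zeta\cdot W}=m(|\zeta|)$. Then $m$ is real and $1-\rho^2\le m(\rho)$, while $|m(\rho)|\le e^{-\e^2\rho^2/2}$. So $\kappa=\int_0^\infty\rho^2m(\rho)^2d\rho$ is finite and at least $1/14$. By Plancherel's theorem,
\[
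(\vec Rf,\vec g)=\frac1\kappa\int_0^\infty t^3\sum_{i,j}(\partial_i\partial_jN_tf,\partial_iN_tg_j)\,\frac{dt}t .
\]
Group the scales into geometric progressions of ratio $\e$ and use translation invariance of $dx$. This gives
\begin{equation}\label{rep}
|(\vec Rf,\vec g)|\le14\log\frac1\e\;\sup_t\int\E\sum_{k\ge0}t_k^3\,|\nabla^2N_{t_k}f(X_k)|\,|\nabla N_{t_k}\vec g(X_k)|\,dx .
\end{equation}

\emph{Step 1: a single term.} Define
\[
a_k=\frac{\E_k\big(\sqrt{U_k^+}-\sqrt{U_k}\big)^2}{U_k},\qquad
b_k=\frac1{U_k}\E_k\Big[U_k^+\Big|\frac{f_k^+}{U_k^+}-\frac{f_k}{U_k}\Big|^2\Big].
\]
Let $o_k$ be the sum of $a_k$, $b_k$ and the two analogous quantities for $(\vec g,V)$. Since
\[
|f_k^+-f_k|\le U_k^+|f_k^+/U_k^+-f_k/U_k|+|U_k^+-U_k|,
\]
we have $\E_k[|f_k^+-f_k|^2/(U_k^++U_k)]\le4U_ko_k$. By the Cauchy--Schwarz and H\"older inequalities, any $h=h(\gamma_k)$ therefore satisfies
\begin{equation}\label{CS}
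\E_k\big[|f_k^+-f_k|\,|h|\big]\le(8o_kU_k\overline U_k)^{1/2}\|h\|_{2\ell'} .
\end{equation}
The same holds for $(\vec g,V)$. Differentiating the density of $\gamma_k$ gives
\begin{align*}
(\e t_k)^2\nabla^2N_{t_k}f(X_k)&=\E_k[(f_k^+-f_k)(\gamma_k\otimes\gamma_k-I)],\\
\e t_k\nabla N_{t_k}\vec g(X_k)&=\E_k[(\vec g_k^{\,+}-\vec g_k)\otimes\gamma_k].
\end{align*}
Pair these with a matrix $A$ of norm one, and apply \eqref{CS} with $h=\gamma_k\cdot A\gamma_k-\operatorname{tr}A$ and $h=|A\gamma_k|$, respectively. Gaussian polynomials of degree two satisfy $\|\cdot\|_q\le(q-1)\|\cdot\|_2$ for $q\ge2$ \cite[Chapter 5]{Ja}, so $\|h\|_{2\ell'}\le C_\ell$ in both cases. Put $\Pi_k=U_kV_k$ and $\overline\Pi_k=\overline U_k\overline V_k\ge\Pi_k$. The $k$-th term in \eqref{rep} is then at most
\[
C_\ell\,\e^{-3}o_k(\Pi_k\overline\Pi_k)^{1/2}.
\]

\emph{Step 2: summation.} Let $\tilde U_k=2U_k-|f_k|^2/U_k\in[U_k,2U_k]$, and define $\tilde V_k$ likewise. By concavity, $\sqrt{U_k},\tilde U_k,\sqrt{V_k},\tilde V_k$ and their geometric mean $Y_k$ are supermartingales along $\F_0\subset\F_0^+\subset\F_1\subset\cdots$. Moreover $\Pi_k^{3/8}\le Y_k\le\sqrt2\,\Pi_k^{3/8}$. Expanding the squares in $a_k$ and $b_k$, we find
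\[
\E_k\sqrt{U_k^+}=\sqrt{U_k}\,(1-a_k/2),\qquad \E_k\tilde U_k^+=\tilde U_k-U_kb_k\le\tilde U_k(1-b_k/2).
\]
H\"older's inequality now gives $\E_kY_{k+1}\le Y_k(1-o_k/32)$. On $\{2^{i-1}<Y_k\le2^i\}$, the supermartingale $\min(Y_k,2^i)$ thus has conditional decrement at least $2^io_k/64$. Hence, for every stopping time $\tau$,
\[
\E\sum_{k\ge\tau}o_k\one_{\{2^{i-1}<Y_k\le2^i\}}\le64\,\PP(\tau<\infty).
\]
Take for $\tau$ the first $k$ with $2^{i-1}<Y_k\le2^i$ and $2^{j-1}<\overline\Pi_k\le2^j$. Such a $k$ can exist only if $i\le3j/8+2$. It follows that
\begin{align*}
\E\sum_ko_k(\Pi_k\overline\Pi_k)^{1/2}
&\le64\sum_{j\in\mathbb Z}\ \sum_{i\le3j/8+2}2^{4i/3+j/2}\,\PP\big(\sup_k\overline\Pi_k>2^{j-1}\big)\\
&\le C\,\E\sup_k\overline\Pi_k. \qedhere
\end{align*}
\end{proof}

We turn to the geometry of $A_p$ weights. H\"older's inequality, applied to $1=(w^{1/2})^{2/(p+1)}\sigma^{(p-1)/(p+1)}$, shows that for every ball $B$ and every set $D$,
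\begin{equation}\label{holder}
\Big(\frac{|D\cap B|}{|B|}\Big)^{p+1}\av w_B\le Q\,\av{w^{1/2}\one_D}_B^2 .
\end{equation}
In particular $\av w_B\le Q\av{w^{1/2}}_B^2$. The next lemma adds Gaussian decay on caps.

\begin{lemma}\label{cap}
Let $B=B(0,\sqrt n)$, $|\theta|=1$, $\lambda\ge0$ and $\Gamma=\{x\in B:x\cdot\theta\ge\lambda\}$. Then
\[
w(\Gamma)\le C_p\,Q\,e^{-\lambda^2/320}\,|B|\,\av{w^{1/2}}_B^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $\lambda\le\sqrt n$ and, by \eqref{holder}, that $\lambda$ exceeds a large absolute constant. Put
\[
\delta=1/40,\qquad c=\delta\lambda^2/2,\qquad h=\delta\lambda\theta,
\]
so that $|h|^2=2\delta c$. Let $y$ and $y'$ be independent and uniform in $B(0,\sqrt{(1-4\delta)c})$ and $B(0,\sqrt{n-c})$, respectively. Set $B_y=B(h+y,\sqrt{n-c})$; then $|B_y|\le e^{-c/2}|B|$.

Every $x\in\Gamma$ satisfies $|x-h|^2\le n-2c$. So $x\in B_y$ if $(x-h)\cdot y\ge0$, and $x\in B_{-y}$ otherwise. Thus $\Gamma\subset B_y\cup B_{-y}$ for every $y$.

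Next we show that these smaller balls typically lie close to $\partial B$. Let $z=y+y'$ and
\[
D=\{x\in B:|x-h|^2\ge n-5\delta c\}.
\]
A uniform point $u$ of $B(0,\rho)$ with $\rho^2\le n$ satisfies $\E(\rho^2-|u|^2)\le2$ and $\E(u\cdot v)^2\le|v|^2$ for every $v$. Therefore
\[
\E\big||z|^2-(n-4\delta c)\big|\le4+2\sqrt c,\qquad \E|2z\cdot h|\le\sqrt c .
\]
When both random variables on the left are at most $\delta c$, we have $h+z\in D$. As $c$ is large, $\PP(h+z\notin D)\le1/8$. By Markov's inequality and symmetry, with probability at least $1/2$ the set $D$ fills at least half of each of $B_y$ and $B_{-y}$. For such $y$, \eqref{holder} yields
\[
w(\Gamma)^{1/2}\le\big(2^{p+1}Qe^{-c/2}|B|\big)^{1/2}\big(\av{w^{1/2}\one_D}_{B_y}+\av{w^{1/2}\one_D}_{B_{-y}}\big).
\]
Averaging in $y$ and squaring,
\[
w(\Gamma)\le2^{p+5}Qe^{-c/2}|B|\,\big(\E(w^{1/2}\one_D)(h+z)\big)^2 .
\]
The density of $z$ is radial and nonincreasing, being a convolution of normalized indicators of centred balls. So at $x\in D$ the density of $h+z$ is at most
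\[
|B(0,|x-h|)|^{-1}\le(1-5\delta c/n)^{-n/2}|B|^{-1}\le e^{5\delta c}|B|^{-1}.
\]
Since $D\subset B$ and $-c/2+10\delta c=-\lambda^2/320$, the lemma follows.
\end{proof}

Let $\alpha(y)$ and $\beta(y)$ be the averages of $w$ and $\sigma$ over $B(y,\sqrt n)$, and put $\underline\alpha(y)=\av{w^{1/2}}^2_{B(y,\sqrt n)}$. We can now compare averages at different centres.

\begin{lemma}\label{centres}
For all $y,z\in\R^n$,
\begin{equation}\label{two}
\alpha(y)^5\beta(z)^{4(p-1)}\le C_p\,Q^5\,\underline\alpha(y)\,e^{C_p|y-z|^2}.
\end{equation}
\end{lemma}

\begin{proof}
Translate so that $y=0$ and $z=-d\theta$, with $|\theta|=1$ and $d\ge0$. Put $\Lambda=\underline\alpha(0)\beta(z)^{p-1}$. The claim is equivalent to
\[
\alpha(0)\beta(z)^{p-1}\le C_pQ\Lambda^{1/5}e^{C_pd^2}.
\]
If $\Lambda\le1$, this follows from $\alpha(0)\le Q\underline\alpha(0)$.

Otherwise take $\lambda=\sqrt{320\log\Lambda}$, and let $B$ and $\Gamma$ be as in Lemma \ref{cap}. The ball $B^*=B(z,\sqrt{n+2d\lambda+d^2})$ contains both $B\setminus\Gamma$ and $B(z,\sqrt n)$, and $|B^*|\le e^{d\lambda+d^2/2}|B|$. The $A_p$ condition on $B^*$ gives
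\[
\frac{w(B\setminus\Gamma)}{|B|}\,\beta(z)^{p-1}\le Qe^{p(d\lambda+d^2/2)} .
\]
Lemma \ref{cap} gives $|B|^{-1}w(\Gamma)\beta(z)^{p-1}\le C_pQ$. Add these two estimates and use $pd\lambda\le\frac15\log\Lambda+400p^2d^2$.
\end{proof}

The Gaussian factor in \eqref{two} disappears after averaging over the small steps of the walk. The resulting inequality is the main point of the proof.

\begin{lemma}\label{key}
There is $\e_p>0$ such that, for $\e\le\e_p$ and all $x,t,k$,
\[
\overline w_k\,\big(\overline w_k\,\overline\sigma_k^{\,p-1}\big)^4\le C_p\,Q^5\,\underline w_k .
\]
\end{lemma}

\begin{proof}
By translation and dilation we may take $k=0$, $x=0$ and $t=1$. Let $Z=W-\xi_0$. Since $w_0^+=\E[\alpha(Z)|\gamma_0]$, and similarly for $\sigma$, we have
\begin{equation}\label{reduce}
\overline w_0\le\|\alpha(Z)\|_2,\qquad\overline\sigma_0\le\|\beta(Z)\|_2,\qquad\underline w_0=\|\underline\alpha(Z)\|_{1/2}.
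\end{equation}

We use Maurey's property $(\tau)$ \cite{Ma}. If $\phi,\psi\ge0$ on $\R^d$ satisfy $\phi(u)\psi(v)\le e^{|u-v|^2/4}$ for all $u,v$, then $\E\phi(\gamma)\,\E\psi(\gamma)\le1$ for a standard Gaussian $\gamma$. This is the Pr\'ekopa--Leindler inequality applied to
\[
\phi(u)e^{-|u|^2/2}\,\psi(v)e^{-|v|^2/2}\le e^{-|(u+v)/2|^2}.
\]

To transfer it to $Z$, define $\rho(s)$ by $(\rho(s)/\sqrt n)^n=\PP(|\gamma_0|\le s)$. The map $u\mapsto\rho(|u|)u/|u|$ sends the law of $\gamma_0$ to that of $\xi_0$. It is $\sqrt e$-Lipschitz. Indeed, $\rho(s)/s$ decreases, so $0\le\rho'(s)\le\rho(s)/s\le\rho'(0)$, and
\[
\rho'(0)^n=(2\pi)^{-n/2}|B(0,\sqrt n)|\le e^{n/2}.
\]
Each partial sum of $Z$ is therefore, in law, a Lipschitz image of a standard Gaussian vector. The squared Lipschitz constant is at most $\e^2+\sum_{k\ge1}\e^{2k}(\e^2+e)\le5\e^2$. By Fatou's lemma, continuous $\phi,\psi\ge0$ satisfy
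\begin{equation}\label{tau}
\phi(y)\psi(z)\le e^{|y-z|^2/(20\e^2)}\ \text{ for all }y,z\quad\Longrightarrow\quad\E\phi(Z)\,\E\psi(Z)\le1 .
\end{equation}

Let $\mu=\max\{2,1/(2p-2)\}$. Choose $\e_p\le1/4$ so that $20\e_p^2\mu C_p\le1$, with $C_p$ from \eqref{two}. Raising \eqref{two} to the power $\mu$ and applying \eqref{tau}, we get
\[
\|(\alpha^5/\underline\alpha)(Z)\|_2\,\|\beta(Z)\|_2^{4(p-1)}\le\|(\alpha^5/\underline\alpha)(Z)\|_\mu\,\|\beta(Z)^{4(p-1)}\|_\mu\le C_pQ^5 .
\]
By H\"older's inequality, $\|\alpha(Z)\|_2^5\le\|(\alpha^5/\underline\alpha)(Z)\|_2\|\underline\alpha(Z)\|_{1/2}$. Now use \eqref{reduce}.
\end{proof}

The last lemma is a martingale variant of the mixed $A_p$--$A_\infty$ estimates of Hyt\"onen and Lacey \cite{HL}. Put $q_k=w_k\sigma_k^{p-1}\ge1$.

\begin{lemma}\label{mixed}
Let $p\ge2$ and $M,K\ge1$. Let $\I$ be a random set of indices with $\{k\in\I\}\in\F_k$. Suppose that for $k\in\I$,
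\[
M\le q_k<2M,\qquad w_k\le K\underline w_k,\qquad\sigma_k\le K^{1/(p-1)}\underline\sigma_k .
\]
If $F_k,G_k$ are positive, adapted and nondecreasing, with limits $F,G$, then
\[
\E\sup_{k\in\I}w_k\sigma_kF_kG_k\le C_pM^{1/p}K^{1/p'}(\E\sigma F^p)^{1/p}(\E wG^{p'})^{1/p'} .
\]
\end{lemma}

\begin{proof}
Let $\Phi=\sup_{k\in\I}\sigma_k^{1/p}F_k$ and $\Psi=\sup_{k\in\I}w_k^{1/p'}G_k$. We have $\underline\sigma_kF_k^p\le(\E_k[\sigma^{1/2}F^{p/2}])^2$, and similarly for $w$ and $G$. Doob's $L^2$ inequality gives
\[
\E\Phi^p\le4K^{1/(p-1)}\E\sigma F^p,\qquad\E\Psi^{p'}\le4K\,\E wG^{p'} .
\]
For $i,j\in\mathbb Z$, let $\tau_i$ be the first $k\in\I$ with $F_k>2^i$, and let $\nu_j$ be the first $k\in\I$ with $G_k>2^j$. Put $\vartheta=(p-2)/(p-1)$ and
\[
\Phi_0^p=\sum_{i:\,\tau_i<\infty}2^{ip}\sigma_{\tau_i},\qquad
\Psi_0^{p'}=\sum_{j:\,\nu_j<\infty}2^{jp'}w_{\nu_j}\sup_{k\ge\nu_j}\Big(\frac{w_k}{w_{\nu_j}}\Big)^{\vartheta p'} .
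\]
Since $\vartheta p'<1$, Doob's weak type inequality bounds the expectation of the last supremum, given $\F_{\nu_j}$, by $(1-\vartheta p')^{-1}$. Optional stopping and summation of geometric series then give
\[
\E\Phi_0^p\le2\,\E\sigma F^p,\qquad\E\Psi_0^{p'}\le C_p\,\E wG^{p'} .
\]
As $1/(p(p-1))\le1/p'$, the lemma will follow from H\"older's inequality once we show that
\begin{equation}\label{pointwise}
w_k\sigma_kF_kG_k\le CM^{1/p}(\Phi\Psi_0+\Phi_0\Psi),\qquad k\in\I .
\end{equation}

Choose $i,j$ with $2^i<F_k\le2^{i+1}$ and $2^j<G_k\le2^{j+1}$, and let $\tau=\max(\tau_i,\nu_j)$. Then $\tau\in\I$, $\tau\le k$, $F_k\le2F_\tau$ and $G_k\le2G_\tau$. The identities
\[
w_k\sigma_k=q_k^{1/(p-1)}w_k^\vartheta=q_k^{1/p}\sigma_k^{1/p}w_k^{1/p'}
\]
show that
\begin{equation}\label{back}
w_k\sigma_k\le CM^{1/p}\sigma_\tau^{1/p}w_\tau^{1/p'}(w_k/w_\tau)^\vartheta .
\end{equation}
If $\tau=\nu_j$, then \eqref{back} bounds the left side of \eqref{pointwise} by $CM^{1/p}\Phi\Psi_0$. If $\tau=\tau_i$ and $w_k\le w_\tau$, it gives the bound $CM^{1/p}\Phi_0\Psi$. Finally, if $\tau=\tau_i$ and $w_k>w_\tau$, then $\sigma_k\le2\sigma_\tau$. Hence $w_k\sigma_k\le CM^{1/p}\sigma_\tau^{1/p}w_k^{1/p'}$, and we again obtain $CM^{1/p}\Phi_0\Psi$.
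\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{assembly}

Fix $\e=\min(\e_p,\e_{p'})$. Choose $s$ with $1<s<\min(p,p')$, depending only on $p$, and define $\ell>1$ by $1/\ell=1/s+1/(2s')$. We claim that for all $x$ and $t$,
\begin{equation}\label{goal}
\E\sup_k\overline U_k\overline V_k\le C_pQ^{r_p}(\E\,U^pw)^{1/p}(\E\,V^{p'}\sigma)^{1/p'} .
\end{equation}
Since $\int\E\varphi(X)\,dx=\int\varphi$, Lemma \ref{domination} and H\"older's inequality in $x$ then give \eqref{bilinear}. By \eqref{dual}, the claim is unchanged when $(p,w,U)$ and $(p',\sigma,V)$ are exchanged. So we assume $p\ge2$.

Define
\[
F_k=\max_{j\le k}\Big(\frac{\E_j[\sigma(U/\sigma)^s]}{\sigma_j}\Big)^{1/s},\qquad
G_k=\max_{j\le k}\Big(\frac{\E_j[w(V/w)^s]}{w_j}\Big)^{1/s}.
\]
Doob's inequality in $L^{p/s}(\sigma\,d\PP)$ and $L^{p'/s}(w\,d\PP)$ gives
\[
\E\sigma F^p\le C_p\E\,U^pw,\qquad\E wG^{p'}\le C_p\E\,V^{p'}\sigma .
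\]
Apply H\"older's inequality first given $\F_k^+$ and then given $\F_k$. Since $s'>2$, we get
\[
\overline U_k\le\big(\E_k[\sigma(U/\sigma)^s]\big)^{1/s}\,\overline\sigma_k^{\,1/s'}\le F_k\sigma_k(\overline\sigma_k/\sigma_k)^{1/2},
\]
and likewise for $\overline V_k$. With $\overline q_k=\overline w_k\overline\sigma_k^{\,p-1}\ge q_k$, it follows that
\begin{equation}\label{bump}
\overline U_k\overline V_k\le(\overline q_k/q_k)^{1/2}\,w_k\sigma_kF_kG_k .
\end{equation}

For powers of two $1\le M\le L$, let
\[
\I_{M,L}=\{k:M\le q_k<2M,\ L\le\overline q_k<2L\}.
\]
These sets cover all indices. H\"older's inequality, as in \eqref{holder}, gives $w_k\le q_k\underline w_k$ and $\sigma_k\le q_k^{1/(p-1)}\underline\sigma_k$. Lemma \ref{key}, applied to $(p,w)$ and to $(p',\sigma)$, gives
\[
w_k\le C_pQ^5\,\overline q_k^{\,-4}\,\underline w_k,\qquad
\sigma_k\le\big(C_pQ^5\,\overline q_k^{\,-4}\big)^{1/(p-1)}\underline\sigma_k .
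\]
Thus Lemma \ref{mixed} applies to $\I_{M,L}$ with $K=\min\{2M,C_pQ^5L^{-4}\}$. (If this number is less than $1$, the set is empty.) By \eqref{bump}, we obtain \eqref{goal} with a constant multiple of
\[
\sum_{M\le L}(L/M)^{1/2}M^{1/p}K^{1/p'}
\]
in place of $Q$. Using $K^{1/p'}\le(2M)^{1/p'-1/4}K^{1/4}$, we bound this sum by
\begin{align*}
C_p\sum_{M\le L}L^{1/2}M^{1/4}\min\{L,Q^5L^{-4}\}^{1/4}
&\le C_p\sum_L\min\{L,Q^{5/4}L^{-1/4}\}\\
&\le C_pQ .
\end{align*}
This proves \eqref{goal} and Theorem \ref{main}. \qed

\section{The heat and Poisson characteristics}\label{flowsec}

We now prove Theorem \ref{flows}. The subordination formula reads
\[
P_{\sqrt t}=\int_0^\infty\sqrt{\frac t{2\pi}}\,s^{-3/2}e^{-t/(2s)}H_s\,ds .
\]
Its density is at least $1/(10t)$ on $[t,2t]$. So $S_t\le10P_{\sqrt t}$ as kernels, and $Q_p^S\le10^p\tilde Q_p$.

For every ball $B$ and $i,j\ge0$ we have $\av w_{2^iB}\av\sigma_{2^jB}^{p-1}\le2^{np|i-j|}Q_p(w)$. Splitting the Gaussian kernels into dyadic annuli therefore gives, as in \cite{PV},
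\begin{equation}\label{finite}
Q_p^H(w)+Q_p^S(w)\le C_{n,p}\,Q_p(w).
\end{equation}

For the norm estimate, let $Q$ denote $Q_p^H(w)$ or $Q_p^S(w)$. We repeat Section \ref{proofsec} with the steps $\xi_k=\sqrt{T_k}\,\gamma_k'$, where the $\gamma_k'$ are further standard Gaussians and all variables are independent. For $Q_p^H$ take $T_k=1$, and for $Q^S_p$ take $T_k$ uniform on $[1,3/2]$. The vector $W$ is still radial with coordinate variances at most $2$. Lemmata \ref{domination} and \ref{mixed} and Section \ref{assembly} are unchanged, so only Lemma \ref{key} needs a new proof.

Put $Z=\e\gamma_0$ and $\eta=W-Z$. Given the $T_k$, the vector $\eta$ is Gaussian with covariance $\Theta I$, where
\[
\Theta=T_0+\sum_{k\ge1}\e^{2k}(\e^2+T_k)\in[1,2-\e^2].
\]
In the first case $\Theta$ is constant, and in the second it has density at most $2$. In particular $w(X)$ and $\sigma(X)$ are integrable. Redefine
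\[
\alpha(y)=\E w(y+\eta),\quad\beta(y)=\E\sigma(y+\eta),\quad\underline\alpha(y)=\big(\E w^{1/2}(y+\eta)\big)^2 .
\]
Then $\alpha\beta^{p-1}\le2^pQ$, and \eqref{reduce} and \eqref{tau} remain true. It remains to check \eqref{two}, with a constant independent of $\e$.

Let $d=|y-z|$ and $z^*=5y-4z$. Since $\Theta\ge1$, the function $\alpha(y)e^{|y|^2/2}$ is a mixture of log-convex functions and so is log-convex. As $y=\frac45z+\frac15z^*$, this gives
\[
\alpha(y)^5\le e^{10d^2}\alpha(z)^4\alpha(z^*)\le e^{10d^2}(2^pQ)^5\beta(z)^{-4(p-1)}\beta(z^*)^{-(p-1)} .
\]
Let $\Gamma_y$ be the Gaussian density with centre $y$ and covariance $\Theta I$, and let $a=2/(p+1)$. Then
\[
\int\Gamma_y^a\,\Gamma_{z^*}^{1-a}=\exp\Big(-\frac{a(1-a)|y-z^*|^2}{2\Theta}\Big)\ge e^{-2d^2}.
\]
Insert the factor $1=(w^{1/2})^a\sigma^{1-a}$, average over $\Theta$, and apply H\"older's inequality. The result is $\beta(z^*)^{-(p-1)}\le e^{2(p+1)d^2}\underline\alpha(y)$. This proves \eqref{two}, and with it Theorem \ref{flows}. \qed

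\medskip
The gain over the Poisson characteristic is already visible for $w=|x|^2$ and $n\ge4$, where $\tilde Q_2(w)=\infty$. On $B=B(y,\rho)$ we have $\av w_B=|y|^2+\frac n{n+2}\rho^2$. Superharmonicity and rearrangement give $\av{w^{-1}}_B\le\min\{|y|^{-2},\frac n{n-2}\rho^{-2}\}$. Hence $Q_2(w)\le7/3$ in all these dimensions.

\section{Sharpness in every dimension}

We prove the lower bound in Theorem \ref{sharp}. Let $\mathcal H$ be the Hilbert transform. For $0<s<1$, consider Buckley's weights \cite{Bu} on $\R$:
\[
v_s=|x|^{(p-1)(1-s)}\quad(p\le2),\qquad v_s=|x|^{s-1}\quad(p>2).
\]
They satisfy $Q_p(v_s)\le C_ps^{-1/r_p}$ and $\|\mathcal H\|_{L^p_{v_s}\to L^p_{v_s}}\ge c_p/s$. For $p\le2$ the second bound follows by testing on $f=x^{s-1}\one_{(0,1)}$, for which $|\mathcal Hf(x)|\ge1/(\pi sx)$ when $x>2$. For $p>2$ it follows by duality.

Now let $n\ge2$ and $w(x)=v(x_1)$, where $v\in A_p(\R)$. The first coordinate of a uniform point of $B(0,\sqrt n)$ has density $c_n(1-u^2/n)_+^{(n-1)/2}$. Bernoulli's inequality gives $c_n^{-1}\ge\int_{-1}^1(1-u^2)\,du>1$, so this density is at most $e^{-u^2/4}$. By \eqref{finite} in dimension one,
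\[
Q_p(w)\le C_pQ_p^H(v)\le C_pQ_p(v).
\]

The weight $w$ is invariant under dilations of $(x_2,\dots,x_n)$. So the multipliers
\[
i\zeta_1\big(\zeta_1^2+\delta^2(\zeta_2^2+\dots+\zeta_n^2)\big)^{-1/2},\qquad\delta>0,
\]
all have the same norm on $L^p_w$ as $R_1$. As $\delta\to0$ they converge strongly on $L^2$ to the Hilbert transform in $x_1$, up to sign. Testing on tensor products and applying Fatou's lemma along a subsequence, we get
\[
\|\mathcal H\|_{L^p_v\to L^p_v}\le\|\vec R\|_{L^p_w\to L^p_w}.
\]
For large $A$, take $v=v_s$ with $s$ a suitable constant multiple of $A^{-r_p}$. For bounded $A$, take $v=1$. This proves Theorem \ref{sharp}. \qed

\begin{thebibliography}{99}
\bibitem{Bu} S. Buckley, Estimates for operator norms on weighted spaces and reverse Jensen inequalities, Trans. Amer. Math. Soc. 340 (1993).
\bibitem{CF} R. Coifman, C. Fefferman, Weighted norm inequalities for maximal functions and singular integrals, Studia Math. 51 (1974).
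\bibitem{CS} A. Criado, F. Soria, On the dimension dependence of some weighted inequalities, arXiv:1312.4761.
\bibitem{CDO} A. Culiuc, F. Di Plinio, Y. Ou, A sparse estimate for multisublinear forms involving vector-valued maximal functions, arXiv:1709.09647.
\bibitem{Da} K. Dahmani, Sharp dimension free bound for the Bakry--Riesz vector, arXiv:1611.07696.
\bibitem{DPS} K. Domelevo, S. Petermichl, K. A. \v Skreb, Continuous sparse domination and dimensionless weighted estimates for the Bakry Riesz vector, arXiv:2211.10762.
\bibitem{DPW} K. Domelevo, S. Petermichl, J. Wittwer, A linear dimensionless bound for the weighted Riesz vector, arXiv:1501.07880.
\bibitem{GV} R. Gundy, N. Varopoulos, Les transformations de Riesz et les int\'egrales stochastiques, C. R. Acad. Sci. Paris 289 (1979).
\bibitem{Hy} T. Hyt\"onen, The sharp weighted bound for general Calder\'on--Zygmund operators, Ann. of Math. 175 (2012).
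\bibitem{HL} T. Hyt\"onen, M. Lacey, The $A_p$--$A_\infty$ inequality for general Calder\'on--Zygmund operators, Indiana Univ. Math. J. 61 (2012).
\bibitem{Ja} S. Janson, Gaussian Hilbert Spaces, Cambridge University Press, 1997.
\bibitem{Ma} B. Maurey, Some deviation inequalities, Geom. Funct. Anal. 1 (1991).
\bibitem{OSS} Y. Ouyang, D. Spector, C. B. Stockdale, A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\R^n$, arXiv:2608.18068.
\bibitem{P} S. Petermichl, The sharp weighted bound for the Riesz transforms, Proc. Amer. Math. Soc. 136 (2008).
\bibitem{PV} S. Petermichl, A. Volberg, Heating of the Ahlfors--Beurling operator: weakly quasiregular maps on the plane are quasiregular, Duke Math. J. 112 (2002).
\bibitem{SZ} L. Slavin, P. Zatitskii, Dimension-free estimates for semigroup BMO and $A_p$, arXiv:1908.02602.
\bibitem{St} E. M. Stein, Some results in harmonic analysis in $\R^n$, for $n\to\infty$, Bull. Amer. Math. Soc. 9 (1983).
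\end{thebibliography}

\end{document}
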